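\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\Span}{\mathrm{span}}
\newcommand{\RE}{\mathrm{Re}\,}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\oV}{\overline{V}}
\newcommand{\tV}{\widetilde{V}}
\newcommand{\tZ}{\widetilde{Z}}
\newcommand{\tG}{\widetilde{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

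\title[Proper holomorphic maps among symmetric domains]{Degree bounds and classification of proper holomorphic maps among symmetric domains of type I}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Write
\[
\Omega_{r,s}=\{Z\in M(r,s,\CC): I-ZZ^*>0\}
\]
for the bounded symmetric domain of type I. Its rank is $\min(r,s)$. Give $V=\CC^{r+s}$ the Hermitian form $\ip{x}{x'}=\sum_{j\le r}x_j\bar x'_j-\sum_{j>r}x_j\bar x'_j$, and identify $Z$ with the row space of $(I,Z)$. Then $\Omega_{r,s}$ is the set of positive definite $r$-planes in $V$, and the positive lines form the generalized ball $D_{r,s}$. Throughout, $r,s\ge2$, $\Omega=\Omega_{r,s}$, $\Omega'=\Omega_{r',s'}$, and $V'$ is the Hermitian space of $\Omega'$. Put
\[
\cC=\{(x,y)\in V\times V:\ip xy=0\}.
\]

\begin{definition}
Let $f,g:\Omega\to\Omega'$ be holomorphic.
\begin{enumerate}
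\item The maps $f$ and $g$ are \emph{equivalent} if $f\in\Aut(\Omega')\circ g\circ\Aut(\Omega)$.
\item A \emph{polynomial moduli map} of $f$, of bidegree $(a,b)$ and degree $a+b$, is a nonzero map $G:\cC\to V'$ given by polynomials homogeneous of degree $a$ in $x$ and $b$ in $\bar y$, such that
\begin{equation}\label{moduli}
G(x,y)\in f(Z),\quad G(y,x)\in f(Z)^\perp\qquad(Z\in\Omega,\ x\in Z,\ y\in Z^\perp).
\end{equation}
\end{enumerate}
\end{definition}

Seo \cite{Seo15} classified the proper holomorphic maps $\Omega_{r,r}\to\Omega_{r+1,r+1}$ under three assumptions: the map preserves the maximal invariantly geodesic subspaces, the induced map of generalized balls is monomial, and a certain quotient polynomial is linear or has nonnegative coefficients. She found the maps $\diag(Z,h(Z))$ and, for $r=2$, two quadratic maps. We remove all three assumptions and allow any target of rank at most $3r-3$. The first step holds for every target, and no boundary regularity is assumed anywhere.

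\begin{thm}\label{degree}
A holomorphic map $f:\Omega_{r,s}\to\Omega_{r',s'}$ is proper if and only if it has a polynomial moduli map. In that case it has one whose bidegree satisfies
\begin{equation}\label{bound}
a(r-1)+b(s-1)\le r'-1,\qquad a(s-1)+b(r-1)\le s'-1.
\end{equation}
This is sharp for every $(a,b)\ne(0,0)$: if $r',s'$ give equality in \eqref{bound}, there is a proper map all of whose polynomial moduli maps are polynomial multiples of a single one of bidegree $(a,b)$.
\end{thm}

Moduli maps, and the use of radial limits to construct them, are due to Mok and Tsai \cite{MT,Tsai}. Those of bidegree $(a,0)$ give the rational maps between generalized balls used by Ng \cite{Ng} and Seo. For them the sum of the inequalities \eqref{bound} has the form of the degree bound that D'Angelo conjectured for rational proper maps between balls (see \cite{LP}). Our use of orthogonality follows Gao and Ng \cite{GN21}. Gao \cite{Gao} combines the Hopf lemma with a count of orthogonal subspaces, as we do, for maps that are holomorphic near $\overline\Omega$ and preserve Shilov boundaries.

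The classification uses two constructions. The first is the feedback connection of systems theory, a map $\pi:\Omega_{r'+1,s'+1}\to\Omega_{r',s'}$ given by
\[
\pi\begin{pmatrix}m&M_{12}\\ M_{21}&M_{22}\end{pmatrix}=M_{22}+\frac{M_{21}M_{12}}{1-m}\qquad(m\in\CC).
\]
For the second, let $Q$ be a positive semidefinite Hermitian form on $V$. Give $S^2V$ the Hermitian form $(x^2,x'^2)\mapsto Q(x,x')\ip x{x'}$, and let $E_Q$ be the quotient by its radical. For generic $Z$ let $f_Q(Z)$ be the image of $S^2Z$ in $E_Q$.

\begin{thm}\label{main}
Let $2\le r\le s$, $r'\le s'$ and $r'\le3r-3$. A holomorphic map $\Omega_{r,s}\to\Omega_{r',s'}$ is proper if and only if it is equivalent to one of the following:
\begin{enumerate}
\item $\diag(Z_1,h(Z))$;
\item $\pi\big(U_1\,\diag(Z_1,Z_2,h(Z))\,U_2\big)$, where $U_1,U_2$ are constant unitary matrices;
\item $(f_Q(Z),0)$, where $r'=3r-3$, $Q$ has rank at least three, and $E_Q$ has positive index $3r-3$.
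\end{enumerate}
Here $Z_1,Z_2\in\{Z,Z^t\}$, and $h$ is any holomorphic map into a type I domain of the appropriate size, possibly with no rows or no columns.
\end{thm}

The maps in (1) are said to be of \emph{diagonal type}. The forms $Q$ in (3) are listed in Lemma \ref{EQ}. All three types have moduli maps of degree at most two. By Theorem \ref{degree} with $(a,b)=(3,0)$, the statement therefore fails for $r'=3r-2$. For such larger ranks we prove Theorem \ref{degree} but give no list of maps.

Earlier classification results give conditions under which every proper map is of diagonal type \cite{Tsai,Ng,KZ,Chan,HLTX,KMS}. The widest range of ranks known to us is $r'\le2r-2$, due to Kim, Mok and Seo \cite{KMS}. It covers $\Omega_{r,r}\to\Omega_{r+1,r+1}$ for $r\ge3$, but not for $r=2$. In that range \eqref{bound} forces $a+b=1$, which gives a new proof of their theorem for type I. Kim \cite{Kim} proved rationality theorems under boundary regularity assumptions. Theorem \ref{main} is an analogue of the classification of rational maps $\mathbb B^n\to\mathbb B^N$ for $N\le3n-3$ \cite{HJ,HJX,AHJY}. The study of quadratic maps through the form $Q$ goes back to \cite{DA,Lebl}, and the quadratic maps $D_{2,2}\to D_{3,3}$ were described in \cite{GN18}.

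For the target of Seo's generalized Whitney map we determine the equivalence classes. The case $r=s=2$ completes her classification.

\begin{cor}\label{whitney}
Let $2\le r\le s$. A proper holomorphic map $\Omega_{r,s}\to\Omega_{2r-1,2s-1}$ that is not of diagonal type is equivalent to exactly one of the following, none of which is of diagonal type:
\begin{enumerate}
\item the generalized Whitney map of \cite{Seo15};
\item one further map of the form $\pi(U_1\diag(Z,Z)U_2)$;
\item if $r=s$, the maps of the form $\pi(U_1\diag(Z,Z^t)U_2)$ listed in Section \ref{corollaries}, which make up two one-parameter families and two single maps;
\item if $r=s=2$, Ng's map $Z\mapsto S^2Z$ \cite{Seo15}.
\end{enumerate}
\end{cor}

In particular there are uncountably many inequivalent polynomial proper maps $\Omega_{2,2}\to\Omega_{3,3}$ without zero blocks (Example \ref{family}). Seo \cite{Seo16} had found a family of inequivalent maps into $\Omega_{2r-1,2s}$.

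Chan \cite[Problem 2]{Chan}, in connection with a conjecture of Ng, Tu and Yin, asked whether the first of Seo's assumptions always holds. He proved it when $\min(r',s')<\max(r,s)$. The answer is no, and the exact threshold is as follows.

\begin{cor}\label{geodesic}
If $\min(r',s')\le r+s-2$, every proper holomorphic map $\Omega_{r,s}\to\Omega_{r',s'}$ sends each maximal invariantly geodesic subspace into another. There are proper holomorphic maps $\Omega_{r,s}\to\Omega_{r+s-1,r+s-1}$ that send no generic subspace of this kind into another.
\end{cor}

Section 2 fixes notation and recalls the extension theorem of Mok and Tsai. Section 3 constructs polynomial moduli maps, bounds their degree and analyses degrees one and two. In Section 4 we construct proper maps, finish the proofs and give examples.

\section{Preliminary}

\subsection{Basic facts and terminology}
A \emph{Hermitian space} $W$ is a finite-dimensional complex vector space with a nondegenerate Hermitian form. The \emph{positive index} of a Hermitian form is the largest dimension of a positive definite subspace. Let $\Omega(W)$ be the set of maximal positive definite subspaces; it is a point if $W$ is definite. Its closure consists of the graphs $M$ of contractions. The null vectors of such an $M$ form its radical $M\cap M^\perp$. We use two standard facts.
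\begin{enumerate}
\item[(A)] If $\phi$ maps a connected manifold holomorphically into $\overline{\Omega(W)}$, the radical $R$ of $\phi(z)$ is independent of $z$, and $\phi/R$ maps into $\Omega(R^\perp/R)$. This is the maximum principle.
\item[(B)] If $F\subset W$ has an orthogonal basis with exactly $k$ positive or null vectors, the positive index of $F^\perp$ is that of $W$ minus $k$.
\end{enumerate}

Let $\oV$ be $V$ with the conjugate complex structure and the form $(x,x')\mapsto-\ip{x'}x$. The map $Z\mapsto Z^\perp$ is a biholomorphism $\Omega(V)\to\Omega(\oV)$. In the coordinates $\tau(\xi,\eta)=(\bar\eta,\bar\xi)$ on $\oV$ it is $Z\mapsto Z^t$. The group $\Aut(\Omega)$ is generated by $U(V)$ and, when $r=s$, the transposition.

The symbol $V_i$ always stands for $V$ or $\oV$. In the first case we put $Z_i=Z$ and $x_i=x$, and in the second $Z_i=Z^\perp$ and $x_i=y$. For $\tV=V_1\oplus\dots\oplus V_\mu$ we put $\tZ=Z_1\oplus\dots\oplus Z_\mu\in\Omega(\tV)$.

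\subsection{Invariantly geodesic subspaces}
The maximal invariantly geodesic subspaces of $\Omega$ are the sets $\{Z:x\in Z\}$ with $x$ positive and $\{Z:y\in Z^\perp\}$ with $y$ negative \cite{Ng}. For a null vector $e\ne0$, the boundary component $\partial_e\Omega$ consists of the $Z\in\overline\Omega$ with radical $\CC e$.

Put $n=r+s$. We regard $\cC$ as a complex quadric in $V\times\oV$. It defines the flag manifold $\cF\subset\PP(V)\times\PP(\oV)$, on which $GL(V)$ acts holomorphically and transitively by $g(x,y)=(gx,(g^*)^{-1}y)$. Here $g^*$ is the adjoint for $\ip{\ }{\ }$. The swap $\sigma(x,y)=(y,x)$ is an antiholomorphic involution. Its fixed points $(e,e)$, with $e$ null, form a totally real submanifold of maximal dimension, so their nonempty open subsets are Zariski dense in $\cF$. Every line bundle on $\cF$ is some $\mathcal O(a,b)$, and its sections are bihomogeneous polynomials.

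Let $\cD\subset\cF$ be the domain where $x$ is positive and $y$ is negative. It parametrizes the characteristic subdomains
\[
\Omega_p=\{Z\in\Omega:x\in Z,\ y\in Z^\perp\}\cong\Omega_{r-1,s-1},\qquad p=(x,y)\in\cD.
\]

\begin{thm}[Mok--Tsai {\cite[\S2]{MT}}; see also {\cite[\S2.1]{KMS}}]\label{MT}
Every meromorphic function on $\cD$ extends to a rational function on $\cF$.
\end{thm}

\begin{lem}\label{ideal}
If $G,G'$ are polynomial moduli maps of $f$, there are polynomials $\alpha,\beta$ in $x,\bar y,\bar x',y'$ such that
\[
\ip{G(x,y)}{G'(x',y')}=\alpha\,\ip x{x'}+\beta\,\ip{y'}y\quad\text{on }\cC\times\cC.
\]
\end{lem}

\begin{proof}
Let $Y\subset V^2\times\oV^2$ be defined by the four equations expressing $\Span(x,y')\perp\Span(y,x')$. The strata where $\Span(x,y')$ has dimension $2,1,0$ are irreducible, of dimensions $4n-4$, $3n-1$, $2n$. As $n\ge4$, $Y$ is an irreducible complete intersection. The equations have independent differentials on the first stratum, so they generate a prime ideal. On a nonempty open subset of $Y$ there is $Z\in\Omega$ with $x,y'\in Z$ and $y,x'\in Z^\perp$. There the left side vanishes by \eqref{moduli}, so it lies in the ideal.
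\end{proof}

\section{Polynomial moduli maps}

\subsection{Existence}
\begin{prop}\label{exist}
Let $f:\Omega\to\Omega'$ be proper. There are $d\ge1$ and a bihomogeneous polynomial map $\omega:\cC\to\bigwedge^dV'$, with decomposable values and with zero set of codimension at least two in $\cF$, having the following properties. Let $\cM$ be the space of contractions of $\omega$ with elements of $\bigwedge^{d-1}V'^*$. Where $\omega(p)\ne0$, let $\cN(p)=\{G(p):G\in\cM\}$ be the $d$-plane defined by $\omega(p)$.
\begin{enumerate}
\item Every nonzero $G\in\cM$ is a polynomial moduli map of $f$.
\item For a dense set of null vectors $e$ we have $\omega(e,e)\neq0$, and there is a holomorphic map $f_e:\partial_e\Omega\to\overline{\Omega'}$ whose values have radical $\cN(e,e)$ and which satisfies \eqref{moduli} for all $Z\in\partial_e\Omega$ and $G\in\cM$.
\end{enumerate}
\end{prop}

\begin{proof}
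For $p\in\cD$ put
\[
\cA^+(p)=\bigcap_{Z\in\Omega_p}f(Z),\qquad\cA^-(\sigma p)=\bigcap_{Z\in\Omega_p}f(Z)^\perp.
\]
By the identity theorem, $Z$ may be restricted to any open piece of $\Omega_p$. So locally each of these spaces is the solution space of linear equations depending holomorphically on its argument. Their dimensions take minimal values $k^\pm$ off proper analytic subsets, and they define meromorphic maps from $\cD$ and $\sigma\cD$ to Grassmannians. By Theorem \ref{MT} they extend to rational maps on $\cF$, still written $\cA^\pm$. Let $d$ be the generic dimension of $\cN=\cA^+\cap\cA^-$. Let $\mathcal B\subsetneq\cF$ be a Zariski closed set off which $\cA^\pm$ are regular and $\dim\cN=d$.

Take orthogonal vectors $e_\pm$ with $\ip{e_\pm}{e_\pm}=\pm1$, and put
\[
p_\zeta=(e_++\zeta e_-,\ \bar\zeta e_++e_-),\qquad Z(\zeta,X)=\CC(e_++\zeta e_-)\oplus X,
\]
where $X\in\Omega(\{e_+,e_-\}^\perp)$. For $|\zeta|<1$ the planes $Z(\zeta,X)$ fill $\Omega_{p_\zeta}$. For $|\zeta|=1$ and $e=e_++\zeta e_-$ they fill $\partial_e\Omega$, and $p_\zeta=(e,e)$ in $\cF$. Choose $e_\pm$ generic, so that $p_0\notin\mathcal B$ and both intersections over $\Omega_{p_0}$ have minimal dimension. Then $p_\zeta\notin\mathcal B$ for all but finitely many $\zeta$.

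By the theorems of Fatou and Vitali, for almost every $\zeta$ with $|\zeta|=1$ the maps $X\mapsto f(Z(t\zeta,X))$ converge locally uniformly as $t\uparrow1$. The limit is a holomorphic map $f_e$ on $\partial_e\Omega$, with values in $\partial\Omega'$ because $f$ is proper. Passing to the limit gives $\cA^+(p_\zeta)\subset\bigcap_Zf_e(Z)$.

Equality holds for almost every $\zeta$. Indeed, choose finitely many $X_i$ such that $\bigcap_if(Z(0,X_i))$ has dimension $k^+$. The linear system $\xi f(Z(\zeta,X_i))=\eta$ in $(\xi,\eta)\in V'$ has a minor of size $\dim V'-k^+$ that is nonzero at $\zeta=0$. This minor is a bounded holomorphic function, so its radial limits are nonzero almost everywhere. Hence $\dim\bigcap_Zf_e(Z)\le k^+$. In the same way $\cA^-(p_\zeta)=\bigcap_Zf_e(Z)^\perp$ almost everywhere. By (A), $\cN(e,e)$ is therefore the radical of every $f_e(Z)$, and it is nonzero. Thus $d\ge1$. The vectors $e$ so obtained, with their multiples, are dense in the null cone.

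Let $\omega$ be the Pl\"ucker vector of $\cN$, written without common factor. Its contractions satisfy \eqref{moduli} for generic $(x,y)$, and hence always by continuity. Letting $t\uparrow1$ gives \eqref{moduli} for $f_e$.
\end{proof}

\subsection{The degree bound}
\begin{prop}\label{estimate}
The bidegree $(a,b)$ of $\omega$ satisfies
\[
a(r-1)+b(s-1)\le r'-d,\qquad a(s-1)+b(r-1)\le s'-d.
\]
\end{prop}

\begin{proof}
Take bases $e_1,e_2$ and $e_1',e_2'$ of two null planes, with $\ip{e_i}{e_j'}=\delta_{ij}$, and put $N=\Span(e_1,e_2)$. Consider the lines
\[
\Lambda_1=\{(x,e_1):x\in N\},\qquad\Lambda_2=\{(e_1,y):y\in N\}
\]
in $\cF$. A generic $GL(V)$-translate of a curve misses a given subvariety of codimension two, and $U(V)$ is Zariski dense in $GL(V)$. So we may assume that $\omega$ has no zero on $\Lambda_1\cup\Lambda_2$. This condition is open, so we may also assume that Proposition \ref{exist}(2) holds for $e=e_1$. Put $R=\cN(e_1,e_1)$.

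\smallskip
\emph{Step 1: a family of forms.} Let $U$ be the span of all $G(p)$ with $G\in\cM$ and $p\in N\times N$. It is a null subspace by Lemma \ref{ideal}. For $T\in\mathrm{End}(V)$ put $\partial_TG(p)=\frac d{dt}G(e^{tT}p)|_{t=0}$, which is complex linear in $T$. For $p,q\in N\times N$ and real $t$, Lemma \ref{ideal} gives $\ip{G(e^{tT}p)}{G'(e^{-tT^*}q)}=0$. Hence
\[
\ip{\partial_TG(p)}{G'(q)}=\ip{G(p)}{\partial_{T^*}G'(q)}.
\]
The left side is antilinear in $G'(q)$ and the right side is linear in $G(p)$. So their common value defines a sesquilinear form $\Psi_T$ on $U$, which depends linearly on $T$. If $p=(x,y)$ satisfies $Tx=T^*y=0$, then $\Psi_T(G(p),\cdot)=0$.

\smallskip
\emph{Step 2: a Hopf lemma.} Let $T_0z=\ip z{e_2'}e_2'$. We claim that $\Psi_{T_0}(v,v)\ne0$ for $v\in U\setminus R$. Fix a maximal positive subspace $X$ of $\{e_1,e_2,e_1',e_2'\}^\perp$. For $\RE t>0$ put
\[
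Z_t=\Span(e_1,e_2+te_2')\oplus X\in\partial_{e_1}\Omega.
\]
By (A), $f_{e_1}(Z_t)/R$ is the graph of a strict contraction $\Phi(t)$, holomorphic in $t$. Harnack's inequality for $1-\RE(\xi\Phi(t)\eta^*)$, with unit vectors $\xi,\eta$, gives
\[
1-\|\Phi(t)\|\ge t\,(1-\|\Phi(1)\|)\qquad(0<t\le1).
\]
Write $v=\sum G_i(p_i)$ and put $v(t)=\sum G_i(e^{tT_0}p_i)$. For $t>0$ we have $e^{tT_0}p_i\in Z_t\times Z_t^\perp$, so $v(t)\in f_{e_1}(Z_t)$. Since $v\notin R$, it follows that $\ip{v(t)}{v(t)}\ge ct$ for small $t>0$, with $c>0$. But $\ip{v(t)}{v(t)}=2t\,\RE\Psi_{T_0}(v,v)+O(t^2)$. This proves the claim.

\smallskip
\emph{Step 3: degree is bounded by span.} Let $U_i\subset U$ be the span of the planes $\cN(p)$, $p\in\Lambda_i$. For $x=\lambda_1e_1+\lambda_2e_2$ put
\[
T_xz=\big(\lambda_1\ip z{e_2'}-\lambda_2\ip z{e_1'}\big)e_2'.
\]
Then $T_x$ is linear in $x$, $T_xx=T_x^*e_1=0$, and $T_{e_1}=T_0$. By Step 1, $v\mapsto\Psi_{T_x}(v,\cdot)$ defines a map of vector bundles on $\Lambda_1\cong\PP^1$,
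\[
U_1/\cN\longrightarrow\overline U^{\,*}\otimes\mathcal O(1).
\]
By Step 2 it is injective on the fibre over $x=e_1$. So the degree of $U_1/\cN$ is at most its rank. This degree is $a$, because $\omega$ has no zero on $\Lambda_1$. Thus $\dim U_1\ge d+a$. Using $T_y^*$ on $\Lambda_2$ gives $\dim U_2\ge d+b$.

\smallskip
\emph{Step 4: counting.} The space $V_0=\{e_1,e_1'\}^\perp$ has signature $(r-1,s-1)$. For $z\in V_0$ put
\[
U_1(z)=\Span\{G(e_1+tz,e_1)\},\qquad U_2(z)=\Span\{G(e_1,e_1+tz)\},
\]
where $G\in\cM$ and $t\in\CC$. These spaces contain $R$, and $U_i(e_2)=U_i$. So for $z$ in a Zariski open subset of $V_0$, the quotients $U_1(z)/R$ and $U_2(z)/R$ have dimensions at least $a$ and $b$. Choose an orthogonal basis $z_j$ of $V_0$ in this subset. By Lemma \ref{ideal}, all the spaces $U_1(z_j)$, $U_2(z_j)$ are orthogonal to each other and to $R$.

If $z_j$ is positive, choose $Z\in\partial_{e_1}\Omega$ containing it. Then $U_1(z_j)\subset f_{e_1}(Z)$ and $U_2(z_j)\subset f_{e_1}(Z)^\perp$. Hence $U_1(z_j)/R$ is positive definite and $U_2(z_j)/R$ is negative definite. If $z_j$ is negative, choose $Z$ with $z_j\in Z^\perp$; the signs are then reversed. Since $R^\perp/R$ has signature $(r'-d,s'-d)$, both inequalities follow.
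\end{proof}

\subsection{Properness}
\begin{prop}\label{proper}
A holomorphic map $f:\Omega\to\Omega'$ with a polynomial moduli map $G$ is proper.
\end{prop}

\begin{proof}
We first show that the line $\CC G$ has finite stabilizer in $SL(V)$. Otherwise there is a traceless $T\ne0$ such that $G\circ e^{tT}$ is a multiple of $G$ for all $t$. As $T$ is not scalar, $\ip{Tx}x$ does not vanish identically on the null cone. So there is a null $x$ with $G(x,x)\ne0$ and, after rescaling $T$, with $\ip{Tx}x=1$. The two components of $e^{tT}(x,x)$ have squared norms $2t+O(t^2)$ and $-2t+O(t^2)$. This point thus lies in $\cD$ for small $t>0$ and in $\sigma\cD$ for small $t<0$. By \eqref{moduli}, $G(x,x)$ is both positive and negative, which is absurd.

If $f$ is not proper, there is a sequence $g_j\to\infty$ in $SU(V)$ with $f(g_j0)$ convergent in $\Omega'$. After passing to a subsequence, $f\circ g_j$ converges to a holomorphic map $f_\infty:\Omega\to\Omega'$. Also $G\circ g_j/\|G\circ g_j\|$ converges to some $G_\infty$ in the finite-dimensional space of maps of the same bidegree. Then $G_\infty$ is a polynomial moduli map of $f_\infty$.

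By the first paragraph, the $SL(V)$-orbits of $[G]$ and $[G_\infty]$ in projective space both have dimension $\dim SL(V)$. The boundary of an orbit of an algebraic group consists of orbits of smaller dimension, so these two orbits coincide. The map from $SL(V)$ onto this orbit is a finite covering. Hence $g_j$ has a convergent subsequence, a contradiction.
\end{proof}

\subsection{Classifying moduli maps of degree at most two}
Degree zero is impossible, since $f(Z)\cap f(Z)^\perp=0$.

\begin{lem}\label{linear}
A map $f$ has a polynomial moduli map of degree one if and only if it is of diagonal type.
\end{lem}

\begin{proof}
Such a moduli map is a nonzero linear map $L:V_1\to V'$ with $LZ_1\subset f(Z)$ and $LZ_1^\perp\subset f(Z)^\perp$. By Lemma \ref{ideal}, $\ip{Lx}{Lx'}=c\ip x{x'}$. Since $L$ is nonzero on some positive vector, $c>0$. So $V'=LV_1\oplus W$ with $W=(LV_1)^\perp$, and $f(Z)=LZ_1\oplus h(Z)$ with $h(Z)=f(Z)\cap W$. The converse is clear.
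\end{proof}

Let $Q$ be positive semidefinite of rank $\mu\ge1$, and write $Q(x,x)=\sum_{i=1}^\mu|\ip x{u_i}|^2$ with independent $u_i$. After a unitary change of the $u_i$ we may assume that they are mutually orthogonal and that the numbers $\epsilon_i=\ip{u_i}{u_i}$ are nonincreasing. In $V^{\oplus\mu}$ put
\begin{equation}\label{GQ}
\tG(x)=(\ip x{u_1}x,\dots,\ip x{u_\mu}x).
\end{equation}
For $i<j$, let $\nu_{ij}\in V^{\oplus\mu}$ have $u_i$ in place $j$, $-u_j$ in place $i$, and zeros elsewhere. Put $\kappa=\min(\mu,r)$ and
\[
m_Q=r+(r-1)+\dots+(r-\kappa+1).
\]

\begin{lem}\label{EQ}
The values of $\tG$ span the orthogonal complement of the $\nu_{ij}$, and $E_Q$ is this complement modulo its radical. For generic $Z$, $\dim f_Q(Z)=m_Q$. The positive index of $E_Q$ is at least $m_Q$, with equality if and only if
\begin{equation}\label{eps}
\epsilon_i+\epsilon_j\ge0\quad\text{whenever } i<j\text{ and }i\le r.
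\end{equation}
For $\mu\ge3$ the positive index is therefore at least $3r-3$. It equals $3r-3$ exactly when \eqref{eps} holds and either $\mu=3$ or $r\le3$.
\end{lem}

\begin{proof}
As a linear map on $S^2V$, $\tG$ has kernel $S^2(\ker Q)$, hence rank $\mu n-\binom\mu2$. Its values are orthogonal to the $\binom\mu2$ independent vectors $\nu_{ij}$, and $\ip{\tG(x)}{\tG(x')}=Q(x,x')\ip x{x'}$. This gives the first statement. For generic $Z$ the positive definite space $\tG(S^2Z)$ has dimension $\binom{r+1}2-\binom{r-\kappa+1}2=m_Q$.

The $\nu_{ij}$ are mutually orthogonal, with squared norms $\epsilon_i+\epsilon_j$. By (B) the positive index of $E_Q$ is
\[
\mu r-\#\{i<j:\epsilon_i+\epsilon_j\ge0\}.
\]
At most $r$ of the $\epsilon_i$ are nonnegative, so every pair counted has $i\le r$. There are $\mu r-m_Q$ pairs $i<j$ with $i\le r$. The remaining statements follow.
\end{proof}

For $\tV=V_1\oplus V_2$ and $\nu_0=(\nu_1,\nu_2)\in\tV$ with $\nu_1,\nu_2\ne0$, put
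\begin{equation}\label{Gnu}
\tG(x,y)=\big(\ip{x_2}{\nu_2}\,x_1,\ -\ip{x_1}{\nu_1}\,x_2\big)\in\nu_0^\perp,
\end{equation}
using the forms of $V_1$ and $V_2$. If $V_1=V_2$, assume that $\nu_1,\nu_2$ are independent; then \eqref{Gnu} is \eqref{GQ} with $\mu=2$, up to a unitary change in $\CC^2$. For generic $Z$, the values of $\tG$ on $Z\times Z^\perp$ span $\tZ\cap\nu_0^\perp$, and its values on $Z^\perp\times Z$ span $\tZ^\perp\cap\nu_0^\perp$. When $V_1=V_2$ this follows from the dimension count above. When $V_1\ne V_2$, the span contains the hyperplanes $\nu_i^\perp$ of the two summands and one more vector. In both cases the values of $\tG$ span $\nu_0^\perp$.

\begin{prop}\label{quadratic}
Let $r\le s$ and $r'\le3r-3$. Suppose that $f$ has a polynomial moduli map $G$ of degree two and none of degree one. Then either $f$ is equivalent to a map in Theorem \ref{main}(3), or there are $\nu_0\in V_1\oplus V_2$ as above and a linear map $J:\nu_0^\perp\to V'$, preserving the Hermitian forms, such that for generic $Z$
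\begin{equation}\label{J}
J(\tZ\cap\nu_0^\perp)\subset f(Z),\qquad J(\tZ^\perp\cap\nu_0^\perp)\subset f(Z)^\perp.
\end{equation}
\end{prop}

\begin{proof}
Put $K(p,q)=\ip{G(p)}{G(q)}$. By \eqref{moduli}, $K(p,p)\ge0$ on $\cD$ and $K(p,p)\le0$ on $\sigma\cD$, with equality only where $G(p)=0$. To obtain \eqref{J} it suffices to write $G=J\tG$, with $\tG$ as in \eqref{Gnu} and $J$ preserving the forms.

\smallskip
\emph{Bidegree $(2,0)$ or $(0,2)$.} Here $G$ is a quadratic map on $V_1$, whose positive index $r_1$ is at least $r$. By Lemma \ref{ideal}, $K=Q(x,x')\ip x{x'}$ for a Hermitian form $Q\ne0$ on $V_1$. The signs of $K$ show that $Q$ is positive semidefinite; let $\mu$ be its rank. Let $E\subset V'$ be the span of the values of $G$. Modulo its radical, $E$ is isometric to $E_Q$, so $E_Q$ has positive index at most $r'$. If equality holds, then $E^\perp$ is negative definite, and so $E\cong E_Q$ and $V'=E\oplus E^\perp$.

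Suppose $\mu\ge3$. Lemma \ref{EQ} gives $3r_1-3\le m_Q\le r'\le3r-3$. So $r_1=r$, equality holds throughout, and $f(Z)=G(S^2Z_1)$ for generic $Z$. If $V_1=\oV$, then $r=s$ and we compose with the transposition. Thus $f$ is equivalent to $(f_Q,0)$.

Suppose $\mu\le2$. We claim that $G$ vanishes on $\ker Q$. It vanishes at the non-null vectors of $\ker Q$, which are dense in $\ker Q$ if there are any. If there are none, then $n-2\le\dim\ker Q\le r$, so $r=s=\mu=2$. Then $m_Q=3\ge r'$, so $E\cong E_Q$, and the claim holds again. Hence $G=J\tG$ with $\tG$ as in \eqref{GQ}, and $J$ preserves the forms. If $\mu=1$, then $J$ is a moduli map of degree one, which is excluded. If $\mu=2$, we are done.

\smallskip
\emph{Bidegree $(1,1)$.} Now $G$ is a linear map on the hyperplane $\cT\subset V\otimes\oV$ spanned by the $x\otimes y$ with $x\perp y$. By Lemma \ref{ideal} and the Hermitian symmetry of $K$, there are self-adjoint operators $B$ on $V$ and $A$ on $\oV$ such that $K$ is the restriction to $\cT$ of the form defined by $B\otimes1+1\otimes A$.

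Choose $Z$ so that $Z$ and $Z^\perp$ are in general position with respect to the eigenspaces of $B$ and $A$. On $Z\otimes Z^\perp$ the form $K$ is positive semidefinite, its kernel is that of $G$, and its rank is at most $r'<rs$. So its kernel is $Z'\otimes Z''$, where $Z'\subset Z$ and $Z''\subset Z^\perp$ are the lowest eigenspaces of the compressions of $B$ and $A$. Let $k<r$ and $m<s$ be their codimensions. The rank is $rs-(r-k)(s-m)$, which increases with $k$ and $m$. For $k+m=3$ it is one of $3s$, $2s+r-2$, $s+2r-2$, $3r$, all greater than $3r-3$. Hence $k+m\le2$.

For nonzero $x\in Z'$ and $y\in Z''$ we have $G(x,y)=0$, so $Bx\otimes y+x\otimes Ay$ is orthogonal to $\cT$. This tensor has rank at most two, while $\cT^\perp$ is spanned by a tensor of rank $n\ge4$. So it is zero, and $Bx=cx$, $Ay=-cy$, where $c$ is the lowest eigenvalue of the compression of $B$. Replacing $(B,A)$ by $(B-c,A+c)$, we may assume $c=0$.

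Then $Z\cap\ker B=Z'$, so $B$ has rank $k$ by general position. Its form is positive semidefinite of rank $k$ on $Z$, hence positive semidefinite on $V$. The same applies to $A$. So there are linear surjections $\lambda:\oV\to\CC^m$ and $\lambda':V\to\CC^k$ with
\[
K(p,q)=\ip{\tG(p)}{\tG(q)},\qquad\tG(x,y)=\big(x\otimes\lambda(y),\ y\otimes\lambda'(x)\big).
\]
The pairing $\ip xy$ on $\ker\lambda'\times\ker\lambda$ has rank at least $n-2\ge2$. Its zero set is therefore an irreducible quadric, and the products $x\otimes y$ from this quadric span the kernel of $\tG$ on $\cT$. The quadric contains $Z'\times Z''$, so it has a nonempty open subset lying over $\cD$. There $K(p,p)=0$, and so $G(p)=0$. Hence $G=J\tG$, and $J$ preserves the forms.

If $k=0$, then $\tG(\cT)=V^{\oplus m}$. For generic $Z$, $\lambda$ maps both $Z^\perp$ and $Z$ onto $\CC^m$. So the restriction of $J$ to one summand is a moduli map of degree one, which is excluded. The case $m=0$ is excluded in the same way. Thus $k=m=1$, and $\tG$ has the form \eqref{Gnu}.
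\end{proof}

\section{Proper holomorphic maps between bounded symmetric domains}

\subsection{Construction of proper holomorphic maps}\label{construction}
Let $F$ be a positive semidefinite subspace of a Hermitian space $H$, and put $F_0=F\cap F^\perp$. For $M\in\Omega(H)$ let $\pi_F(M)$ be the image of $M\cap F^\perp$ in $F^\perp/F_0$. Since $M^\perp\cap F=M\cap F_0=0$, this image has dimension $\dim M-\dim F$. By (B), $\pi_F$ is a holomorphic map $\Omega(H)\to\Omega(F^\perp/F_0)$. The image of $M^\perp\cap F^\perp$ lies in $\pi_F(M)^\perp$.

If $F=\CC\nu$ with $\nu$ null, we write $\pi_\nu$. Unitary changes of the rows and columns bring $\nu$ to the form $(1,0,\dots,0;1,0,\dots,0)$. Solving $\xi_1=(\xi M)_1$ for $\xi_1$ then shows that $\pi_\nu(M)=\pi(M)$. So the maps in Theorem \ref{main}(2) are the maps $\pi_\nu(Z_1\oplus Z_2\oplus h(Z))$.

\begin{prop}\label{construct}
Let $\tV=V_1\oplus\dots\oplus V_\mu$, let $h:\Omega\to\Omega(W)$ be holomorphic, and let $F\subset\tV\oplus W$ be positive semidefinite. Suppose that $\tG=(c_1x_1,\dots,c_\mu x_\mu,0)$, with polynomials $c_i$, is bihomogeneous and takes its values in $F^\perp$, but not all in $F_0$.
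\begin{enumerate}
\item $G=\tG\bmod F_0$ is a polynomial moduli map of $f(Z)=\pi_F(\tZ\oplus h(Z))$. In particular $f$ is proper.
\item Let $W=0$. Suppose that $G$ does not vanish on a hypersurface of $\cF$, and that for generic null $e$ the space $D_e=\CC e\oplus\dots\oplus\CC e$ satisfies $D_e\cap F=0$ and $\dim(D_e\cap F^\perp)=1$. Then every polynomial moduli map of $f$ is a polynomial multiple of $G$.
\end{enumerate}
\end{prop}

\begin{proof}
For $x\in Z$ and $y\in Z^\perp$ we have $\tG(x,y)\in\tZ\cap F^\perp$ and $\tG(y,x)\in\tZ^\perp\cap F^\perp$. This and Proposition \ref{proper} give (1).

For (2), take $Z\in\partial_e\Omega$. The radical of $\tZ$ is $D_e$. The spaces $\tZ^\perp\cap F$ and $\tZ\cap F_0$ consist of null vectors, so they lie in $D_e\cap F=0$. Hence $f$ extends continuously to $Z$, and the radical of $f(Z)$ is the line $D_e\cap F^\perp$. For any polynomial moduli map $G'$, this line contains $G'(e,e)$ and $G(e,e)$. So $G'\wedge G=0$ on $\cF$. The quotient $G'/G$ is regular in codimension one, and is therefore a polynomial.
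\end{proof}

\begin{proof}[Proof of Theorem \ref{degree}]
By Propositions \ref{exist}, \ref{estimate} and \ref{proper}, only sharpness remains. Put $\mu=a+b$ and $\tV=V^{\oplus a}\oplus\oV^{\oplus b}$, and let $u,v$ span a null plane in $V$. For $1\le i<\mu$ take the vector with $u$ in place $i$, $-v$ in place $i+1$, and zeros elsewhere. These vectors span a null subspace $F$ of dimension $\mu-1$. The signature $(r',s')$ of $F^\perp/F$ gives equality in \eqref{bound}. With
\[
c_i=\prod_{j<i}\ip{x_j}u\prod_{j>i}\ip{x_j}v,
\]
the map $\tG$ has bidegree $(a,b)$ and values in $F^\perp$. If $\tG(x,y)\in F$, then $c_1=c_\mu=0$, or one of $x,y$ lies in $\Span(u,v)$. These conditions have codimension at least two. The conditions on $D_e$ hold when $\ip eu\ne0$. Now apply Proposition \ref{construct}.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
\emph{The listed maps are proper.} For (1) this is clear. For (2), write $\nu=(\nu_1,\nu_2,w)$ and apply Proposition \ref{construct}(1). Use the formula \eqref{Gnu} if $\nu_1,\nu_2\ne0$, and use $\tG=x_i$ if $\nu_i=0$.

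For (3), let $F$ be spanned by the $\nu_{ij}$ with $i\le r$. It is positive semidefinite by \eqref{eps}. The map $\pi_F(Z^{\oplus\mu})$ is proper, with moduli map \eqref{GQ}, and its values have dimension $m_Q$. By Lemma \ref{EQ} it agrees with $f_Q$ for generic $Z$. So $f_Q$ extends to a proper holomorphic map $\Omega\to\Omega(E_Q)$.

\smallskip
\emph{Every proper map is listed.} Let $f$ be proper and not of diagonal type. By \eqref{bound} and Lemma \ref{linear}, it has a polynomial moduli map of degree two and none of degree one. By Proposition \ref{quadratic} we may assume \eqref{J}. We show that $f$ has the form (2).

\smallskip
\emph{Step 1: enlarging the target.} Let $H$ be the orthogonal sum of $V'$ and a plane spanned by null vectors $\nu,\nu'$ with $\ip{\nu'}\nu=1$. Then $V'=\nu^\perp/\CC\nu$. Choose $e\in\tV$ with $\ip e{\nu_0}=1$. The formulas
\[
v\mapsto Jv+\ip ve\nu\quad(v\in\nu_0^\perp),\qquad e\mapsto\nu'+\tfrac12\ip ee\nu
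\]
define an isometric embedding of $\tV$ in $H$. Write $H=\tV\oplus W$ accordingly. Then $\nu=\nu_0+w$ with $w\in W$, and $J$ is induced by the projection $\nu^\perp\to V'$.

\smallskip
\emph{Step 2: the map $h$.} Below, $\tZ^\perp$ is taken in $\tV$. Let $\Sigma$ be the set of $Z$ with $\nu_0\in\tZ$ or $\nu_0\in\tZ^\perp$. It is analytic of codimension at least two, and \eqref{J} holds off $\Sigma$ by continuity.

For $Z\notin\Sigma$ put $L=f(Z)\oplus\CC\nu$. By \eqref{J}, $L$ contains the hyperplane $\tZ\cap\nu^\perp$ of $\tZ$ and is orthogonal to the hyperplane $\tZ^\perp\cap\nu^\perp$ of $\tZ^\perp$. So $L'=L\cap(\tZ\oplus W)$ has codimension at most one in $L$. It does not contain $\nu$, so it is a positive definite complement of $\CC\nu$ in $L$.

Let $h(Z)$ be the projection of $L'$ to $W$. As $L'\cap\tZ=\tZ\cap\nu^\perp$, its dimension is $r'+1-\dim\tZ$, the positive index of $W$. It is holomorphic on $\Omega\setminus\Sigma$, and comparing dimensions gives
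\begin{equation}\label{Lprime}
(\tZ\oplus h(Z))\cap\nu^\perp=L'.
\end{equation}

Let $\nu_+$ be the orthogonal projection of $\nu_0$ to $\tZ$, and put $\rho(Z)=\ip{\nu_+}{\nu_+}$. This is a continuous function on $\Omega$. For $0\ne\eta\in h(Z)$, the vector $\eta-\rho(Z)^{-1}\ip\eta w\nu_+$ lies in $L'$. Hence
\begin{equation}\label{almost}
\ip\eta\eta+\frac{|\ip\eta w|^2}{\rho(Z)}>0.
\end{equation}

\smallskip
\emph{Step 3: $h(Z)$ is positive semidefinite.} Let $P\subset W$ be a maximal negative definite subspace, and put $S=\{Z\notin\Sigma:h(Z)\cap P\ne0\}$. Every negative vector lies in some $P$, so it suffices to show that $S$ is empty.

Suppose it is not. Locally $S$ is the zero set of a determinant. By the Remmert--Stein theorem, its closure $\overline S$ in $\Omega$ is a hypersurface or all of $\Omega$. By \eqref{almost}, $\rho$ is bounded on $\overline S$.

Take $Z\in S$ and orthonormal pairs $q_1,q_2\in Z_1$ and $q_1',q_2'\in Z_1^\perp$ with $|\ip{q_i}{\nu_1}|\ne|\ip{q_i'}{\nu_1}|$ for $i=1,2$. Generic pairs will do, because $\nu_1\ne0$ and $r,s\ge2$. Replacing $q_i$ by $q_i+\zeta_iq_i'$, $|\zeta_i|<1$, in an orthonormal basis of $Z_1$ gives a bidisc in $\Omega$ through $Z$. On it
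\[
\rho\ge\frac{|\ip{q_i+\zeta_iq_i'}{\nu_1}|^2}{1-|\zeta_i|^2}\qquad(i=1,2),
\]
so $\rho\to\infty$ at its whole topological boundary. Thus $\overline S$ meets the bidisc in a compact analytic set of positive dimension, which is impossible.

\smallskip
\emph{Step 4: conclusion.} In matrix form $h$ is bounded, so it extends to a holomorphic map $\Omega\to\overline{\Omega(W)}$. Suppose that its constant radical, given by (A), contains a vector $\eta\ne0$. Then $\ip\eta\nu=\ip\eta w\ne0$ by \eqref{almost}. The linear map
\[
V_1\to\nu^\perp,\qquad v\mapsto v-\frac{\ip v\nu}{\ip\eta\nu}\,\eta
\]
preserves the forms. By \eqref{Lprime} it sends $Z_1$ into $L'$ and $Z_1^\perp$ into $L^\perp$. Modulo $\nu$ it is a moduli map of degree one, a contradiction.

Hence $h$ maps into $\Omega(W)$. By \eqref{Lprime}, $f(Z)=\pi_\nu(\tZ\oplus h(Z))$ off $\Sigma$, and therefore everywhere. \qed

\subsection{Proofs of the corollaries}\label{corollaries}
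For $u,v\in V$, not both zero, put
\begin{align*}
f_{u,v}(Z)&=\pi_{(u,v)}(Z\oplus Z)&&\text{if }\ip uu=-\ip vv,\\
g_{u,v}(Z)&=\pi_{(u,v)}(Z\oplus Z^\perp)&&\text{if }\ip uu=\ip vv.
\end{align*}
The reductions take place in $V\oplus V$ and $V\oplus\oV$. The targets are $\Omega_{2r-1,2s-1}$ and $\Omega_{r+s-1,r+s-1}$ respectively.

In Corollary \ref{whitney}, item (1) is $f_{u,v}$ with $u\perp v$ and $\ip uu=1$. Taking for $u,v$ the first positive and the first negative coordinate vector gives Seo's formula, up to the order of the rows. Item (2) is $f_{u,v}$ with $u,v$ spanning a null plane. Item (3) consists of the maps $g_{u,v}$ with
\begin{enumerate}
\item[(a)] $u,v$ independent, $\ip uu=\cos\phi$, $\ip uv=\sin\phi$, where $0\le\phi\le\pi/2$;
\item[(b)] $u\ne0$ null and $v=cu$, where $0<c\le1$;
\item[(c)] $u,v$ spanning a null plane;
\item[(d)] $u=v$ positive.
\end{enumerate}

\begin{proof}[Proof of Corollary \ref{whitney}]
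Since $2r-1\le3r-3$, Theorem \ref{main} applies.

In case (3) of that theorem we must have $r=2$. Lemma \ref{EQ}, applied to the negative of the form, shows that $E_Q$ has negative index at least $3s-3$. So $s=2$, and $\epsilon_i+\epsilon_j\le0$ whenever $i<j$ and $j\ge\mu-1$. If $\mu=3$, this and \eqref{eps} make all $\epsilon_i$ zero, which is impossible in signature $(2,2)$. If $\mu=4$, they give $\epsilon_1=\epsilon_2=-\epsilon_3=-\epsilon_4$. Up to equivalence $Q$ is then the Euclidean form, and $f_Q(Z)=S^2Z$. This map is not of diagonal type, because its differential vanishes at $0$.

In case (2), dimensions force $W=0$. Up to equivalence the map is $f_{u,v}$ or, if $r=s$, $g_{u,v}$. It has a moduli map of degree one if $u,v$ are dependent in the first case, or if one of them is zero in the second.

Otherwise, let $G$ be induced by \eqref{Gnu}. It vanishes only where $\ip{x_1}{\nu_1}=\ip{x_2}{\nu_2}=0$ or $x_1\in\CC\nu_1$, so Proposition \ref{construct}(2) applies. Hence the map is not of diagonal type, and $G$ is its only quadratic moduli map up to a scalar. The function $K=\ip GG$ is
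\[
\big(|\ip xu|^2+|\ip xv|^2\big)\ip xx\qquad\text{or}\qquad|\ip yv|^2\ip xx-|\ip xu|^2\ip yy.
\]
Conversely, $K$ determines $G$ up to $U(V')$, because the values of $G$ span $V'$. And $G$ determines the map, because its values on $Z\times Z^\perp$ span the image of a generic $Z$.

So equivalence classes correspond to the functions $K$ modulo positive factors, $U(V)$, and, if $r=s$, the substitutions $-K(y,x)$ and $K(\tau y,\tau x)$ that come from transposing the target and the source. None of these $K$ is equivalent to the function belonging to $S^2Z$, where $Q$ has rank four.

For $f_{u,v}$ we may take $u\perp v$, as in \eqref{GQ}. By Witt's theorem there are two classes, according as $\Span(u,v)$ is nondegenerate or null.

For $g_{u,v}$, restricting $K$ to null $x$ or null $y$ shows that it determines $u$ and $v$ up to phases. The two substitutions replace $(u,v)$ by $(v,u)$ and $(\tau v,\tau u)$, and $\tau$ reverses the sign of $\ip uu$. By Witt's theorem, an independent pair is classified by the ratio $|\ip uu|:|\ip uv|$, or by the vanishing of both terms. A dependent pair $v=cu$ is classified by $\min(|c|,|c|^{-1})$ and by whether $u$ is null, and $|c|=1$ if $u$ is not null. This gives (a)--(d).
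\end{proof}

\begin{proof}[Proof of Corollary \ref{geodesic}]
If $\min(r',s')\le r+s-2$, then \eqref{bound} gives $ab=0$, so $G$ depends on one vector only. Let $x$ be non-null with $G(x)\ne0$. By \eqref{moduli}, $f$ sends the subspace defined by $x$ into the subspace defined by $G(x)$. If $G(x)=0$, use a limit of lines $\CC G(x_j)$ with $x_j\to x$.

Now consider $g=g_{u,v}$ with $u,v\ne0$, and put $\nu=(u,v)$. Let $x$ be positive and orthogonal to neither $u$ nor $v$. Suppose that $\xi\in\nu^\perp$ represents a vector of $g(Z)$ for every $Z\ni x$. Then $\xi-t\nu\in Z\oplus Z^\perp$ for some $t=t(Z)$. The second component of $\xi-t\nu$ is orthogonal to $x$, so $t$ does not depend on $Z$. Hence $\xi-t\nu$ lies in $\bigcap_{Z\ni x}(Z\oplus Z^\perp)=\CC x\oplus0$. It is orthogonal to $\nu$, so it is zero. Thus $\bigcap_{Z\ni x}g(Z)=0$.

The space $g(Z)^\perp$ is the image of $(Z^\perp\oplus Z)\cap\nu^\perp$. Exchanging the two components in the argument gives $\bigcap_{Z\ni x}g(Z)^\perp=0$. Negative vectors $x\in Z^\perp$ are treated in the same way.
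\end{proof}

\subsection{More examples}
We write out some of the maps $\Omega_{2,2}\to\Omega_{3,3}$, with $Z=\left(\begin{smallmatrix}z_1&z_2\\z_3&z_4\end{smallmatrix}\right)$.

\begin{example}\label{family}
Let $u=(1,0,0,0)$ and $v=(\cos\theta,\sin\theta,0,0)$. Then $g_{u,v}$ is
\[
Z\mapsto\begin{pmatrix}z_3&z_4&0\\p_1z_1&p_1z_2&q_1\\p_2z_1&p_2z_2&q_2\end{pmatrix},\qquad
\begin{pmatrix}p_1&p_2\\q_1&q_2\end{pmatrix}=\begin{pmatrix}\cos\theta&\sin\theta\\-\sin\theta&\cos\theta\end{pmatrix}Z.
\]
For $0\le\theta\le\pi/2$ these proper polynomial maps are pairwise inequivalent. None of them preserves the maximal invariantly geodesic subspaces.
\end{example}

\begin{example}
Let $u=(1,0,1,0)$ and $v=(0,1,0,1)$, and put $\delta=(z_1-z_4)/\sqrt2$. Then $f_{u,v}$ is
\[
Z\mapsto\begin{pmatrix}\frac{z_1+z_4}2&\frac{z_2}{\sqrt2}&-\frac{z_3}{\sqrt2}\\[2pt]\frac{z_3}{\sqrt2}&z_4&0\\[2pt]-\frac{z_2}{\sqrt2}&0&z_1\end{pmatrix}
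+\frac1{2-z_1-z_4}\begin{pmatrix}\delta\\z_3\\z_2\end{pmatrix}\begin{pmatrix}\delta&z_2&z_3\end{pmatrix}.
\]
This map preserves the maximal invariantly geodesic subspaces, but it is equivalent to none of the maps in \cite[Theorem 1.3]{Seo15}. Together with the previous example, it shows that neither the first assumption of that theorem nor the assumptions on the induced map can be dropped without enlarging its list.
\end{example}

\end{document}
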